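\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=15cm,textheight=22cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}^{n-1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
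\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title{Periodic solutions of prescribed energy for nonlinear Klein--Gordon equations on flat tori: a Weinstein--Moser theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study small time-periodic solutions of a Klein--Gordon equation with an arbitrary analytic nonlinearity, set on a flat torus of any dimension. For almost every mass, we prove that an eigenvalue of multiplicity $n$ of the Laplacian gives rise to at least $n$ geometrically distinct periodic solutions on each energy level in a set of density one at zero. No twist, nondegeneracy or symmetry condition is imposed. This extends the Weinstein--Moser theorem to a problem with small divisors. The proof applies Lusternik--Schnirelmann theory to formal series, and then turns formal solutions into true ones by a continuation from complex masses.
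\end{abstract}

{\small\noindent\textbf{Key Words:} Klein--Gordon equation; periodic solutions; prescribed energy; small divisors; bifurcation from multiple eigenvalues.}

\section{Introduction and main results}

In \cite{We,Mo}, Weinstein and Moser studied the periodic orbits of a finite dimensional Hamiltonian system near an equilibrium. Suppose that the solutions of the linearized system having a given period form a space of dimension $2n$ on which the quadratic part of the energy is positive definite. Their theorem states that each small positive energy level carries at least $n$ periodic orbits with a nearby period. Nothing is assumed on the nonlinear terms.

We are interested in the corresponding question for the nonlinear Klein--Gordon equation
\begin{equation}\label{KG}
\psi_{tt}-\Delta\psi+m\psi=f(x,\psi),\qquad x\in\T^d,\quad m>0,
\end{equation}
where $\T^d$ is a flat torus of dimension $d\ge1$. This is a basic model for a self-interacting scalar field, and it is a Hamiltonian system with energy
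\begin{equation}\label{energy}
H=\int_{\T^d}\Big(\frac12\psi_t^2+\frac12|\nabla\psi|^2+\frac m2\psi^2-F(x,\psi)\Big)dx,\qquad F(x,u)=\int_0^uf(x,u')\,du'.
\end{equation}
Its linear frequencies are the numbers $\sqrt{\la+m}$, where $\la$ is an eigenvalue of $-\Delta$. All of them but the first are multiple.

The usual approach splits the problem into a range equation and a finite dimensional bifurcation equation. The latter is variational, and in finite dimension this is enough to solve it. For \eqref{KG} the range equation contains small divisors, and the Nash--Moser method solves it only for a Cantor set of frequencies and amplitudes. Critical points given by topology may then lie in the gaps of this set. This difficulty appears in \cite{CW2,Cr}, and it is singled out in the survey \cite{Be} as the main obstacle to extending the resonant center theorems to partial differential equations.

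The known results deal with it in one of three ways. The first is to require a nondegenerate solution of the leading order bifurcation equation, along which the frequency varies with the amplitude (a twist condition). This is the setting of Craig and Wayne \cite{CW} for $d=1$, and of Bourgain \cite{Bo}, Berti and Bolle \cite{BB10}, and Gentile and Procesi \cite[Hypothesis 2]{GP} for $d\ge2$; see also \cite{BB06,Si} for completely resonant equations. The second is to keep only a set of frequencies of measure zero for which there are no small divisors \cite{Ba,BB03,BLS}. For wave equations this uses that the linear frequencies are close to an arithmetic progression, which fails on $\T^d$ when $d\ge2$. The third is due to Berti and Bolle \cite{BB08}. For the completely resonant string they weaken the nondegeneracy condition by a variational argument, and they reach generic families of nonlinearities. A minimax theory for small divisor problems was also proposed recently in \cite{Ne}, with announced applications to celestial mechanics, elliptic equations and lattices.

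To our knowledge, it has remained open whether the Weinstein--Moser theorem holds for \eqref{KG}, on a large set of energies, for an \emph{arbitrary} given analytic nonlinearity. We answer this question positively for almost every mass.

\subsection*{Setting and statement of the results}

The torus $\T^d$ is the quotient of $\R^d$ by any lattice. All integrals are taken with respect to normalized measures. Our only assumption is
\begin{itemize}
\item[$(f)$] $f$ is real analytic near $\T^d\times\{0\}$, and $f(x,0)=\partial_uf(x,0)=0$.
\end{itemize}
Two periodic solutions are \emph{geometrically distinct} if neither is a time translate of the other.

\begin{theorem}\label{main}
Assume $(f)$. There exist $c=c(d)>0$ and a set $\mathcal M\subset(0,\infty)$ of full measure with the following property. Let $m\in\mathcal M$ and let $\la$ be an eigenvalue of $-\Delta$ of multiplicity $n$. Then there is a Borel set $\cE\subset(0,\infty)$ with
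\begin{equation}\label{density}
\meas\big((0,\bar\eps)\setminus\cE\big)=O(\bar\eps^{\,1+c})\qquad\text{as }\bar\eps\to0,
\end{equation}
such that, for each $\eps\in\cE$, equation \eqref{KG} has $n$ geometrically distinct smooth periodic solutions of energy $H=\eps$. They have the form
\[
\psi_i(t,x)=\sqrt\eps\,u_i(\omega_it,x),\qquad \omega_i^2=\la+m+O(\eps),\qquad i=1,\dots,n,
\]
where $u_i$ has minimal period $2\pi$. As $\eps\to0$ in $\cE$, $u_i$ converges in $C^\infty$ to a nonzero function $\phi_i(x)\cos t+\tilde\phi_i(x)\sin t$ with $\phi_i,\tilde\phi_i\in\ker(\Delta+\la)$. Moreover, $u_i$ and $\omega_i$ have asymptotic expansions to all orders in powers of a root of $\eps$.
\end{theorem}

\begin{remark}
The set $\mathcal M$ depends on $f$ and on the torus. Nothing is claimed for an individual mass, nor for the energies outside $\cE$. In particular, $\mathcal M$ omits the countably many masses for which one linear frequency is a higher integer multiple of another. On the other hand, no nonlinearity is excluded: the bifurcation equation may be degenerate to all orders, and the frequency may be independent of the amplitude.
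\end{remark}

Thus every linear frequency is a bifurcation point. Since \eqref{KG} has infinitely many degrees of freedom, one also expects the total number of orbits to be unbounded. This is our second result.

\begin{theorem}\label{many}
Assume $(f)$ and let $m\in\mathcal M$. There is a set $\cE_*\subset(0,\infty)$ of density one at $0$ such that, for each $p\in\mathbb N$, every sufficiently small energy level $\eps\in\cE_*$ carries at least $p$ geometrically distinct periodic solutions of \eqref{KG}.
\end{theorem}

To prove Theorem \ref{main}, we do not look for critical points on a Cantor set. We apply the variational argument to the formal Lindstedt series, where there are no gaps. It gives $n$ formal solutions, which are Puiseux series in the amplitude. They may be degenerate, but they can be chosen to be nondegenerate solutions of an auxiliary system $h=0$, built from finitely many derivatives of the bifurcation equation. This step uses ideas from the approximation theorems of Greenberg and Artin \cite{Gr,Ar} and from Wilkie's desingularization argument \cite{Wi}. Puiseux series were used for degenerate subharmonic bifurcations in \cite{CG}.

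The range equation, coupled with $h=0$, can then be solved by a Nash--Moser scheme. The price is that $h=0$ implies the bifurcation equation only at the formal level, so that an error smaller than any power of the amplitude could remain. The main point of the paper is that this error is zero. We run the scheme for complex masses, on cones whose vertices are the good real masses. In the upper part of each cone there are no small divisors and all the series converge, so the error vanishes there. Being holomorphic, it vanishes at the vertex too. Such complex domains come from the work of Herman \cite{He} and of Carminati, Marmi and Sauzin \cite{CMS} on monogenic dependence. That a formal degeneracy can force a true one is known, by other arguments, for finite dimensional Birkhoff normal forms \cite{Ru,EFK}.

Section \ref{secpre} contains the functional setting and the formal reduction. The formal solutions are found in Section \ref{secformal} and continued to complex masses in Section \ref{seccomplex}. Section \ref{seclinear} deals with the small divisors, and Section \ref{sectrue} produces true solutions. Both theorems are proved in Section \ref{secproof}.

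\medskip
\noindent\textbf{Notations}
\begin{itemize}
\item $\Gamma$ is the dual lattice and $\cZ=\Z\times\Gamma$. For $k=(l,j)\in\cZ$, $u_k$ is the coefficient of $e^{\mathrm i(lt+j\cdot x)}$ in $u$, and $\langle k\rangle=\max\{1,|k|\}$.
\item $\langle u,u'\rangle=\iint uu'\,dt\,dx$. It is extended bilinearly to complex functions, and so is $|\nabla u|^2$.
\item $\cW_\sigma$ is the Banach algebra with norm $\|u\|_\sigma=\sum_k|u_k|\exp(\sigma|k|^{1/2})$, $\sigma>0$.
\item For a formal power series $y$, $y^{[M]}$ is the sum of its terms of degree at most $M$.
\item $\cP=\bigcup_{\nu\ge1}\R[[\delta^{1/\nu}]]$, and $\ord y\in[0,\infty]$ is the lowest exponent of $\delta$ in $y$.
\end{itemize}

\section{Preliminary results}\label{secpre}

As there are countably many eigenvalues, we fix $\la$ until the end of the proof of Theorem \ref{main}. Let $V$ be the space of real functions spanned by the modes with $l=\pm1$ and $|j|^2=\la$, so that $\dim V=2n$. Let $\Pi$ be the projection on these modes, $\Pi^\perp=1-\Pi$, and let $\cZ'$ be the set of the other modes.

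We look for solutions of energy $\eps=\delta^2$ of the form
\[
\psi(t,x)=\delta u(\omega t,x),\qquad u=v+w,\quad v=\Pi u,\qquad \omega^2=\Omega:=\la+m+\delta\eta .
\]
We regard $z=(v,\eta)$ as a point of $\R^r$ or $\C^r$, where $r=2n+1$. Set $g(u)=\delta^{-2}f(x,\delta u)$. By $(f)$, for each $\sigma$ this is a holomorphic function of $(\delta,u)\in\C\times\cW_\sigma$ when $|\delta|\|u\|_\sigma$ is small. Let
\[
K(u)=\frac12\langle u_t,u_t\rangle,\qquad U(u)=\iint\Big(\frac12|\nabla u|^2+\frac m2u^2-\delta^{-2}F(x,\delta u)\Big)dt\,dx,
\]
and let $D=(\la+m)\partial_t^2-\Delta+m$. The symbol of $D$ is
\[
D_k(m)=|j|^2-\la l^2-m(l^2-1).
\]
The energy of a solution is constant, hence equal to its time average $\delta^2(\Omega K+U)$. Our problem is therefore equivalent to
\begin{align}
\Phi(z,w)&:=(D+\delta\eta\partial_t^2)w-\delta\Pi^\perp g(v+w)=0,\label{range}\\
B(z,w)&:=\big(\eta v+\Pi g(v+w),\ \Omega K(v+w)+U(v+w)-1\big)=0.\label{bif}
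\end{align}
The maps $\Phi$ and $B$ also depend on $m$ and $\delta$.

Let $\tau=d+2$. For an integer $q\ge2$ we define the compact set
\[
\mathcal C_q=\big\{\mu\in[1/q,q]:\ |D_k(\mu)|\ge q^{-1}\langle k\rangle^{-\tau}\text{ for all }k\in\cZ'\big\}.
\]
For large $q$ the conditions with $|l|\le1$ hold automatically, and the others remove a set of measure $O(1/q)$. Thus $\bigcup_q\mathcal C_q$ has full measure in $(0,\infty)$. For a compact set $E\subset\mathcal C_q$ and $0<b\le1$, we consider the union of cones
\[
X(E,b)=\{\mu+x+\mathrm iy:\ \mu\in E,\ |x|\le y\le b\}\subset\C .
\]
Given such a set $X$ and a Banach space $Y$, let $\cA(X;Y)$ be the space of Lipschitz maps $X\to Y$ which are holomorphic in the interior of $X$. Its norm is the sum of the supremum and of the Lipschitz constant. We write $\cA(X)=\cA(X;\C)$, and we denote the norms of $\cA(X)^r$ and $\cA(X;\cW_\sigma)$ by $|\cdot|_\cA$ and $|\cdot|_\sigma$. The same symbols are used for matrices and operators. Both $\cA(X)$ and $\cA(X;\cW_\sigma)$ are Banach algebras. We call an element \emph{real} if its values at the points of $E$ are real.

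\begin{lemma}\label{lemD}
For $k\in\cZ'$, the norm of $1/D_k$ in $\cA(X(\mathcal C_q,1))$ is at most $C\langle k\rangle^{2\tau+2}$. On each compact subset of the open upper half-plane, $|D_k(m)|\ge c\langle k\rangle^2$ for some $c>0$.
\end{lemma}

\begin{proof}
The function $D_k$ is constant, or affine with a real zero. Hence $|D_k(m)|\ge|D_k(\mu)|/\sqrt2$ on the cone of vertex $\mu$. Since its Lipschitz constant is at most $\langle k\rangle^2$, the first claim follows. The second is clear for $l=\pm1$. For $l\neq\pm1$ it follows from $|D_k|\ge|l^2-1|\operatorname{Im}m$ and $|j|^2\le|D_k|+C(1+l^2)$.
\end{proof}

Equation \eqref{range} can be written $w=\delta D^{-1}(\Pi^\perp g(v+w)-\eta\partial_t^2w)$. So it has a unique formal solution $\hat w=\sum_{i\ge1}\delta^iw_{(i)}(z)$, where each $w_{(i)}$ is a polynomial in $z$. We define the formal series
\begin{equation}\label{GJ}
\hat G(z)=(\hat G^1,\hat G^2)=B(z,\hat w(z)),\qquad \hat J(z)=J(v+\hat w(z)),\qquad\text{where } J=K(1-U).
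\end{equation}
The functional $J$ is a classical form of the Maupertuis action. By Lemma \ref{lemD} and induction, the coefficients of the $w_{(i)}$ are real elements of $\cA(X(\mathcal C_q,1);\cW_\sigma)$ for all $q$ and $\sigma$. Hence the coefficients of the monomials in $(\delta,z)$ of $\hat G$ and $\hat J$ are real elements of $\cA(X(\mathcal C_q,1))$. They are holomorphic in the whole upper half-plane. The proof of Lemma \ref{lemD} applies to cones of any aperture, so their values on $\mathcal C_q$ are their nontangential limits.

Since $v^2$ contains only the harmonics $l=0,\pm2$, we have $\Pi g(v)=0$ at $\delta=0$. Therefore
\begin{equation}\label{G0}
\hat G(z)=\big(\eta v,\ (\la+m)\langle v,v\rangle-1\big)+O(\delta).
\end{equation}

We end this section with two standard forms of the implicit function theorem.

\begin{lemma}\label{hensel}
Let $\mathsf R$ be a commutative ring, $h\in\mathsf R[z][[s]]^r$ and $z^0\in\mathsf R[[s]]^r$. Assume that $\det\partial_zh(z^0)$ is $s^a$ times a unit, and that $h(z^0)\equiv0$ modulo $s^M$ with $M>2a$. Then $h$ has a unique zero $z\equiv z^0$ modulo $s^{a+1}$, and it satisfies $z\equiv z^0$ modulo $s^{M-a}$.
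\end{lemma}

\begin{proof}
The matrix $A=s^a\partial_zh(z^0)^{-1}$ has entries in $\mathsf R[[s]]$. For $z=z^0+s^a\xi$ the equation reads $\xi=-A(s^{-2a}h(z^0)+O(\xi^2))$. The right-hand side is an $s$-adic contraction of $s\mathsf R[[s]]^r$.
\end{proof}

\begin{lemma}\label{newton}
Let $\Psi$ be a holomorphic map between Banach spaces, defined near the closed ball of center $x_0$ and radius $\rho$. Assume that $\|\Psi'(x_0)^{-1}\|\le A$, that $\|\Psi''\|\le A'$ on the ball, and that
\[
2A\|\Psi(x_0)\|\le\rho':=\min\{\rho,(2AA')^{-1}\}.
\]
Then $\Psi$ has a unique zero $x$ with $\|x-x_0\|\le\rho'$. It satisfies $\|x-x_0\|\le2A\|\Psi(x_0)\|$ and $\|\Psi'(x)^{-1}\|\le2A$. It depends holomorphically on parameters if the data do, and it is real if the data are real.
\end{lemma}

\begin{proof}
The map $x\mapsto x-\Psi'(x_0)^{-1}\Psi(x)$ is a contraction of ratio $1/2$ of the ball of radius $\rho'$.
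\end{proof}

\section{Formal solutions and the variational structure}\label{secformal}

In this section $m\in\mathcal C_q$ is fixed. The components of $\hat G$ then belong to $\mathbb A=\R[z][[\delta]]$. Any $y\in\mathbb A$ can be evaluated on $\cP^r$, and $\ord(y(z)-y(z'))\ge\ord(z-z')$.

A \emph{formal solution} is a point $\hat z\in\R[[s]]^r$, where $\delta=s^\nu$ for some integer $\nu\geq1$, such that $\hat G(\hat z)=0$. We call it \emph{regular} if there are an integer $p_0$ and a real polynomial map $Q$ with $r$ components such that
\begin{equation}\label{defh}
\hat h(z)=Q\big(s,z,(\partial_z^\gamma\hat G(z))_{|\gamma|\le p_0}\big)
\end{equation}
satisfies $\hat h(\hat z)=0$ and $\det\partial_z\hat h(\hat z)\ne0$. This property is kept if $\nu$ is replaced by a multiple. A regular formal solution need not be isolated among the formal solutions.

\begin{lemma}\label{deflation}
Let $(z^M)$ be a sequence in $\cP^r$ with $\ord\hat G(z^M)\to\infty$. For every $A>0$, there exist an index $M$ and a regular formal solution $\hat z$ such that $\ord(\hat z-z^M)\ge A$.
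\end{lemma}

\begin{proof}
Fix a nonprincipal ultrafilter on the indices. Let $\fp$ be the set of $y\in\mathbb A$ such that $\ord y(z^M)\to\infty$ along it. This is a prime ideal which contains the components of $\hat G$ and does not contain $\delta$. Let $\mathbb B\subset\mathbb A$ be the $\R$-algebra generated by $\delta$, $z$ and the components of all the $\partial_z^\gamma\hat G$.

Let $p\ge0$ be the largest integer for which there are $h_1,\dots,h_p\in\mathbb B\cap\fp$ whose Jacobian matrix has a minor $\fd\notin\fp$ of size $p$. We may assume that $\fd$ is the minor relative to $z_1,\dots,z_p$. For $i>p$ consider the derivation
\[
Y_iy=\det\frac{\partial(h_1,\dots,h_p,y)}{\partial(z_1,\dots,z_p,z_i)}.
\]
By the maximality of $p$, it maps $\mathbb B\cap\fp$ into itself. We claim that there is $y_0\in\mathbb A\setminus\fp$ such that
\begin{equation}\label{ideal}
\text{each component of }y_0\hat G\text{ belongs to }h_1\mathbb A+\dots+h_p\mathbb A .
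\end{equation}

The ring $T=\mathbb A[1/\delta]$ is the Tate algebra in $r$ variables over $\mathbb F=\R((\delta))$. It is Noetherian and Jacobson. For each maximal ideal $\fm$, the field $T/\fm$ is finite over $\mathbb F$, and $T_\fm$ is a regular local ring of dimension $r$; see \cite[Sections 5.2.6, 6.1.2 and 7.1.1]{BGR}. By the Jacobson property we can choose $\fm\supset\fp T$ with $\fd\notin\fm$. Let $z^*$ be the image of $z$ in $(\mathbb F')^r$, where $\mathbb F'=T/\fm$.

Taylor expansion at $z^*$ identifies the completion of $T_\fm$ with $\mathbb F'[[z-z^*]]$. Indeed, this map is onto because $z_i^*$ is a simple root of its minimal polynomial, and both rings are regular of dimension $r$. In the completion,
\[
h_1,\dots,h_p,\ z_{p+1}-z^*_{p+1},\dots,z_r-z_r^*
\]
are formal coordinates, and the $\fd^{-1}Y_i$ are the partial derivatives with respect to the last $r-p$ of them. If $y\in\mathbb B\cap\fp$, then $y$ and all the $Y_{i_1}\cdots Y_{i_\ell}y$ vanish at $z^*$. So $y$ lies in the ideal generated by $h_1,\dots,h_p$ in the completion. By faithful flatness the same holds in $T_\fm$. Applying this to the components of $\hat G$ and clearing denominators, we get \eqref{ideal}.

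Since $\fd y_0\notin\fp$, there are a finite $a$ and an index $M$ such that
\[
\ord(\fd y_0)(z^M)\le a,\qquad \ord h_i(z^M)\ge2a+A\quad(i\le p).
\]
Take $\nu$ with $z^M\in\R[[s]]^r$. For $i>p$ set $h_i=z_i-\pi_i(s)$, where $\pi_i$ is a polynomial with $\ord(z_i^M-\pi_i)\ge2a+A$. The map $\hat h=(h_1,\dots,h_r)$ has the form \eqref{defh}, and its Jacobian determinant is $\fd$. By Lemma \ref{hensel} it has a zero $\hat z$ with $\ord(\hat z-z^M)\ge a+A$. Then $\fd(\hat z)\ne0$ and $y_0(\hat z)\ne0$, and \eqref{ideal} gives $\hat G(\hat z)=0$.
\end{proof}

Let $S$ be the unit sphere of $V$, and let $\R[S]$ be the ring of polynomial functions on $S$. Time translations act freely on $S$. The quotient is $\CP$, which we endow with the quotient metric. By \eqref{G0} and Lemma \ref{hensel} with $a=0$, there are unique
\[
\rho=(\la+m)^{-1/2}+O(\delta),\qquad\eta=O(\delta)\qquad\text{in }\R[S][[\delta]]
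\]
such that $z(\theta)=(\rho(\theta)\theta,\eta(\theta))$ satisfies $\langle\hat G^1,\theta\rangle=0$ and $\hat G^2=0$. We set $\varphi(\theta)=\hat J(z(\theta))$. By uniqueness, the coefficients of $\varphi$ are invariant under time translations.

\begin{lemma}\label{lemgrad}
The gradient of $\varphi$ on $S$ is $\delta\rho K\,\hat G^1(z(\theta))$. Consequently, for each $\theta\in\cP^{2n}$ with $\langle\theta,\theta\rangle=1$, we have $\ord\hat G(z(\theta))=\ord\nabla\varphi(\theta)-1$.
\end{lemma}

\begin{proof}
Let $u=\rho\theta+\hat w(z(\theta))$, and let $\dot u$ be its derivative along a tangent vector $\xi$. Using $1-U=\Omega K$, then \eqref{range}, and finally $\langle\hat G^1,\theta\rangle=0$, we obtain
\[
d\varphi[\xi]=K(\Omega\,dK-dU)[\dot u]=-K\langle\Omega u_{tt}-\Delta u+mu-\delta g(u),\dot u\rangle=\delta K\langle\hat G^1,\dot u\rangle=\delta\rho K\langle\hat G^1,\xi\rangle.
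\]
It remains to note that $\hat G^1$ is tangent to $S$ and that $\rho K$ is a unit.
\end{proof}

If $\hat z=(\hat v,\hat\eta)$ is a formal solution, \eqref{G0} shows that $\hat v(0)\ne0$ and $\ord\hat\eta\ge1$. We define the \emph{signature} of $\hat z$ as the pair $([\hat v(0)],\hat J(\hat z))\in\CP\times\cP$.

\begin{proposition}\label{propformal}
There exist $n$ regular formal solutions with pairwise different signatures.
\end{proposition}

\begin{proof}
Suppose that the regular formal solutions have only $n'<n$ signatures $(y_i,c_i)$, the case $n'=0$ being allowed. Let $\cN'$ and $\cN$ be the unions of the open balls of radii $\varrho$ and $2\varrho$ centered at the $y_i$. We take $\varrho>0$ so small that the closure of $\cN$ is contractible in $\CP$. The preimages of these sets in $S$ are semialgebraic.

Lemmas \ref{deflation} and \ref{lemgrad} have the following consequence.
\begin{itemize}
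\item[$(*)$] Let $\theta^M\in\cP^{2n}$ be unit vectors with $\ord\nabla\varphi(\theta^M)\to\infty$. For each $A>0$ there are $M$ and $i$ such that $[\theta^M(0)]=y_i$ and $\ord(\varphi(\theta^M)-c_i)\ge A$.
\end{itemize}
We also use the curve selection lemma \cite[Proposition 8.1.13]{BCR}: a semialgebraic subset of $(0,1)\times S$ which has points with arbitrarily small first coordinate contains a curve $(\delta,\theta(\delta))$, $\delta>0$ small, where $\theta$ is a convergent Puiseux series.

\smallskip\noindent\textbf{Step 1:} There is an integer $M_1$ such that $|\nabla\varphi^{[M_1]}|>\delta^{M_1}$ outside $\cN'$ for all small $\delta$.

Otherwise, for each $M$ we find a curve $\theta^M$ outside $\cN'$ on which $|\nabla\varphi^{[M]}|\le\delta^M$. Then $\ord\nabla\varphi(\theta^M)\ge M$ and $[\theta^M(0)]\notin\cN'$. This contradicts $(*)$.

\smallskip\noindent\textbf{Step 2:} Let $\tilde c_i(\delta)$ be the sum of the terms of $c_i$ of order at most $M_1+1$. There is $M>M_1+1$ such that, for all small $\delta$, each critical value of $\varphi^{[M]}$ is within $\delta^{M_1+1}$ of some $\tilde c_i(\delta)$.

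Otherwise, for each such $M$ we find a curve $\theta^M$ of critical points of $\varphi^{[M]}$ on which $|\varphi^{[M]}-\tilde c_i|>\delta^{M_1+1}$ for all $i$. Then $\ord\nabla\varphi(\theta^M)>M$, while $\ord(\varphi(\theta^M)-c_i)\le M_1+1$ for all $i$. Again this contradicts $(*)$.

\smallskip\noindent\textbf{Step 3:} A deformation argument.

Take $M$ as in Step 2, fix a small $\delta$, and view $I=\varphi^{[M]}$ as a smooth function on $\CP$. By Step 1, $|\nabla I|\ge\delta^{M_1}/2$ outside $\cN'$. The union of the closed intervals of centers $\tilde c_i(\delta)$ and radius $2\delta^{M_1+1}$ has at most $n'$ components, and their interiors contain all the critical values. Let $[t_-,t_+]$ be one of these components. Then $t_+-t_-\le4n\delta^{M_1+1}<\varrho\delta^{M_1}/2$.

Consider a negative gradient trajectory starting in $\{I\le t_+\}\setminus\cN$. As long as it avoids $\cN'$, $I$ decreases at a rate bounded from below. If it reaches $\cN'$, it has lowered $I$ by at least $\varrho\delta^{M_1}/2$. Hence the flow carries $\{I\le t_+\}\setminus\cN$ into $\{I\le t_-\}$ in a fixed time. For the Lusternik--Schnirelmann category in $\CP$, this gives
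\[
\cat\{I\le t_+\}\le\cat\{I\le t_-\}+1.
\]
The category of the sublevel sets is constant on each interval of regular values. Thus $n=\cat\CP\le n'$, a contradiction.
\end{proof}

\section{Continuation to complex masses}\label{seccomplex}

Let $\cR$ be the ring of functions of $m$ generated by $1$ and the coefficients of $\hat G$. It is a countable ring of holomorphic functions on the upper half-plane. We call $m_0\in\bigcup_q\mathcal C_q$ \emph{generic} if no nonzero element of $\cR$ takes the value $0$ at $m_0$. By the Luzin--Privalov theorem \cite[Chapter III]{Ko}, a holomorphic function with nontangential limit zero on a set of positive measure vanishes identically. Hence almost every $m_0>0$ is generic.

Fix a generic $m_0\in\mathcal C_q$, and set
\[
E_b=\mathcal C_q\cap[m_0-b/2,m_0+b/2],\qquad X_b=X(E_b,b).
\]
The point $m_0+3\mathrm ib/4$ is interior to all the cones of $X_b$. So the interior of $X_b$ is connected and dense, and an element of $\cA(X_b)$ is determined by its germ at $m_0$. Let $\cO$ be the ring of the germs at $m_0$ of the real elements of the algebras $\cA(X_b)$, $0<b\le1$. A germ is invertible if its value at $m_0$ is not zero.

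\begin{lemma}\label{lift}
Every finite subset of $\R$ is contained in a subfield $\mathbb K\subset\R$ with the following property. The field $\mathbb K$ contains $y(m_0)$ for all $y\in\cR$, and there is a ring homomorphism $\iota:\mathbb K\to\cO$ such that
\[
\iota(c)(m_0)=c\quad(c\in\mathbb K),\qquad\iota(y(m_0))=y\quad(y\in\cR).
\]
\end{lemma}

\begin{proof}
Evaluation at $m_0$ is injective on $\cR$. Its inverse extends to the field of fractions of its image, which gives a first pair $(\mathbb K,\iota)$. It suffices to show that $\iota$ extends from $\mathbb K$ to $\mathbb K(c)$ for any real $c$.

If $c$ is transcendental over $\mathbb K$, we send it to the constant function $c$. Nonzero polynomials in $c$ are then sent to invertible germs, as required. If $c$ is algebraic, we apply $\iota$ to the coefficients of its minimal polynomial. At $m_0$ the resulting polynomial has the simple real root $c$. By the implicit function theorem it has a root in $\cO$ with value $c$ at $m_0$, and we send $c$ to this root.
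\end{proof}

\begin{proposition}\label{propcont}
Let $\hat z$ be a regular formal solution for $m=m_0$. There exist $b>0$, an integer $a\ge0$, a series $\hat Z\in\cA(X_b)[[s]]^r$ with real coefficients, and a polynomial map $Q$ with real coefficients in $\cA(X_b)$, such that $\hat Z=\hat z$ at $m_0$ and, with $\hat h$ defined by \eqref{defh},
\begin{equation}\label{family}
\hat G(\hat Z)=0,\qquad\hat h(\hat Z)=0,\qquad\det\partial_z\hat h(\hat Z)=s^a\times\text{a unit of }\cA(X_b)[[s]].
\end{equation}
\end{proposition}

\begin{proof}
Let $Q_0$ be the polynomial map attached to $\hat z$, and let $a$ be the order in $s$ of the Jacobian determinant at $\hat z$. Apply Lemma \ref{lift} to the coefficients of $Q_0$ and of $\hat z^{[2a]}$. By the existence statement of Lemma \ref{hensel} over $\mathbb K$, and its uniqueness statement over $\R$, we have $\hat z\in\mathbb K[[s]]^r$. Set $Q=\iota(Q_0)$. Applying $\iota$ coefficient by coefficient, we see that $\iota(\hat z)$ satisfies \eqref{family} over the ring $\cO$.

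We still need a common domain for the coefficients of $\iota(\hat z)$. Choose $b$ so that the finitely many coefficients of $Q$ and of $z^0=\iota(\hat z^{[2a]})$ belong to $\cA(X_b)$, and so that the coefficient of $s^a$ in $\det\partial_z\hat h(z^0)$ is invertible there. The relations $\hat h(z^0)\equiv0$ modulo $s^{2a+1}$ and $\det\partial_z\hat h(z^0)\equiv0$ modulo $s^a$ hold for germs, hence on $X_b$. Lemma \ref{hensel}, over the ring of real elements of $\cA(X_b)$, gives a zero $\hat Z$ of $\hat h$. By uniqueness over $\cO$, its germ is $\iota(\hat z)$. So each coefficient of $\hat G(\hat Z)$ has zero germ, and therefore vanishes on $X_b$.
\end{proof}

\section{Inversion of the linearized operator}\label{seclinear}

We first recall the separation property of the singular sites. The argument is due to Bourgain \cite{Bo}; see \cite{BB10}, and \cite{BM} for general flat tori. We include a proof in the form that we need.

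Let $\chi_\Omega(k,k')=j\cdot j'-\Omega ll'$ and $\tau_1=(d+1)^2+1$. For $0<\gamma\le1$, we say that $\Omega$ is \emph{$\gamma$-admissible} if
\[
\big|\det\big(\chi_\Omega(f_i,f_{i'})\big)_{i,i'\le p}\big|\ge\gamma\big(\max_i\langle f_i\rangle\big)^{-\tau_1}
\]
for all linearly independent families $f_1,\dots,f_p$ in $\cZ$.

\begin{lemma}\label{chains}
Let $\mathcal I\subset(0,\infty)$ be a compact interval, and let $C_0>0$. The set of $\Omega\in\mathcal I$ which are not $\gamma$-admissible has measure at most $C\gamma$. Let $\Omega\in\mathcal I$ be $\gamma$-admissible and $\rho\ge1$. If $k_0,\dots,k_L$ are distinct points of $\cZ$ with
\[
|\chi_\Omega(k_i,k_i)|\le C_0,\qquad|k_{i+1}-k_i|\le\rho,
\]
then $L\le C(\rho/\gamma)^\vartheta$, where $\vartheta$ depends only on $d$.
\end{lemma}

\begin{proof}
Each determinant is an affine function of $\Omega$. At $\Omega=-1$ it is the squared length of $f_1\wedge\dots\wedge f_p$, so it is bounded below by a positive constant. If it is small at a point of $\mathcal I$, its slope is therefore bounded away from zero. Thus the subset of $\mathcal I$ on which its modulus is less than $t$ has measure at most $Ct$. There are $O(R^{(d+1)^2})$ families with $\max\langle f_i\rangle\le R$, and summation gives the first claim.

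Let $L_p$ be the supremum of $L$ over the chains whose differences span a space of dimension at most $p$. Then $L_0=0$. Assume that $\ell=L_{p-1}+1$ is finite, and consider a chain with $L\ge\ell$ whose differences span a space $Y$ of dimension $p$. The differences of any subchain of $\ell$ consecutive steps span $Y$. So, for each $i$, $Y$ has a basis made of vectors $f=k_{i'}-k_i$ with $|f|\le\ell\rho$. For these vectors,
\[
2|\chi_\Omega(k_i,f)|=|\chi_\Omega(k_{i'},k_{i'})-\chi_\Omega(k_i,k_i)-\chi_\Omega(f,f)|\le C(\ell\rho)^2.
\]
By admissibility, $\chi_\Omega$ is nondegenerate on $Y$. Let $\pi$ be the $\chi_\Omega$-orthogonal projection onto $Y$. Cramer's rule gives $|\pi k_i|\le C\gamma^{-1}(\ell\rho)^{\tau_1+2p+1}$. Since $k_i-k_0=\pi k_i-\pi k_0$, counting lattice points yields
\[
L_p\le C\big(\gamma^{-1}(\ell\rho)^{\tau_1+2p+1}\big)^{d+1}.
\]
The second claim follows by induction on $p\le d+1$.
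\end{proof}

Let $P_N$ be the projection on the modes $k\in\cZ'$ with $|k|\le N$. On its range we consider
\[
L_N(z,w)=P_N\partial_w\Phi(z,w)P_N=\diag(d_k)-\delta P_Ng'(v+w)P_N,\qquad d_k=|j|^2+m-\Omega l^2 .
\]
We set $\alpha=1/(10\vartheta+5)$.

\begin{proposition}\label{propinv}
Fix $q$ and $R>0$. The following holds if $\delta>0$ is small enough and $N$ is large enough. Let $E\subset\mathcal C_q$ be compact, let $3/2\le\sigma\le2$, and let $(z,w)$ be real on $X(E,b)$ with $|z|_\cA+|w|_\sigma\le R$. Then there is a compact set $E'\subset E$ with $\meas(E\setminus E')\le CN^{-\alpha}$ such that $L=L_{2N}(z,w)$ is invertible on $X(E',b)$, and
\[
|L^{-1}|_{\sigma'}\le\exp(N^{0.3}),\qquad\text{where }\sigma'=\sigma-(\log N)^{-2}.
\]
The constants do not depend on $E$, $\sigma$, $z$, $w$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} An estimate in $\ell^2$.

For $k\in\cZ'$ with $|l|\le1$, $d_k$ equals $|j|^2+m$ or $|j|^2-\la-\delta\eta$. These functions of $m$ are uniformly Lipschitz and bounded away from zero. So the block of $L$ on these modes has a uniformly bounded and uniformly Lipschitz inverse. Its Schur complement $\Sigma(m)$ acts on the modes with $|l|\ge2$, and $\|L^{-1}\|\le C(1+\|\Sigma^{-1}\|)$ in $\ell^2$. The matrix $\Sigma$ is Hermitian for real $m$. It differs from $\diag(d_k)$ by a matrix whose norm and Lipschitz constant are $O(\delta)$.

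For $m,\mu\in X(E,b)$ and $|l|\ge2$, we have
\begin{equation}\label{dk}
d_k(m)-d_k(\mu)=-(m-\mu)(l^2-1)(1+O(\delta)).
\end{equation}
With $A=\diag(l^2-1)\ge3$, it follows that
\begin{equation}\label{mono}
\Sigma(m)-\Sigma(\mu)=-(m-\mu)A^{1/2}(1+\Theta)A^{1/2},\qquad\|\Theta\|\le C\delta.
\end{equation}
For $m>\mu$ in $E$ this gives $\Sigma(m)\le\Sigma(\mu)-(m-\mu)$. Hence each ordered eigenvalue has modulus less than $2N^{-d-2}$ only on a subset of $E$ of diameter at most $4N^{-d-2}$. We remove these $O(N^{d+1})$ subsets. We also remove the $\mu\in E$ for which $\Omega(\mu)$ is not $N^{-\alpha}$-admissible. Since $|\Omega(\mu)-\Omega(\mu')|\ge|\mu-\mu'|/2$, Lemma \ref{chains} shows that the remaining compact set $E'$ satisfies the measure estimate.

From now on $\mu\in E'$, and $m$ lies in the cone of vertex $\mu$. Thus $|m-\mu|\le\sqrt2\,y$, where $y=\operatorname{Im}m$. By \eqref{mono}, for the Hermitian scalar product,
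\[
\operatorname{Im}(\Sigma(m)\xi,\xi)\le-y\|\xi\|^2,\qquad\|\Sigma(m)-\Sigma(\mu)\|\le CN^2y .
\]
If $CN^2y\le N^{-d-2}$, the second inequality gives $\|\Sigma(m)^{-1}\|\le N^{d+2}$. Otherwise the first gives $\|\Sigma(m)^{-1}\|\le1/y\le CN^{d+4}$. In both cases
\begin{equation}\label{l2}
\|L(m)^{-1}\|_{\ell^2\to\ell^2}\le CN^{d+4}.
\end{equation}

\smallskip\noindent\textbf{Step 2:} Reduction to clusters.

Call $k$ singular if $|d_k(\mu)|<1$, and regular otherwise. By \eqref{dk}, $|d_k(m)-d_k(\mu)|\le2|\operatorname{Im}d_k(m)|$ when $|l|\ge2$, and so $|d_k(m)|\ge|d_k(\mu)|/3$. Therefore $|d_k(m)|\ge c>0$ at all regular sites. We link two singular sites if their distance is at most $N^\alpha$, and we call the connected components clusters. As $d_k(\mu)=\chi_{\Omega(\mu)}(k,k)+\mu$, Lemma \ref{chains} bounds their diameters by $CN^{\alpha(2\vartheta+1)}\le N^{1/4}$.

For a matrix $T$ let
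\[
[T]_\sigma=\sum_{f\in\cZ}\exp(\sigma|f|^{1/2})\sup_{k-k'=f}|T_{kk'}|.
\]
This norm is submultiplicative and dominates the $\ell^2$ operator norm. We have $[L-\diag(d_k)]_\sigma\le C\delta$. By a Neumann series, the regular block of $L$ has an inverse which is bounded in this norm. Its Schur complement $\Xi$ acts on the singular sites, and $[\Xi-\diag(d_k)]_\sigma\le C\delta$. Write $\Xi=\Xi_0+\Xi_1$, where $\Xi_0$ keeps the entries whose two indices lie in the same cluster. Then
\begin{equation}\label{off}
[\Xi_1]_{\sigma'}\le\exp\big(-N^{\alpha/2}(\log N)^{-2}\big),
\end{equation}
which is smaller than any power of $1/N$. Since $\Xi^{-1}$ is a block of $L^{-1}$, \eqref{l2} and \eqref{off} give $\|\Xi_0^{-1}\|_{\ell^2\to\ell^2}\le CN^{d+4}$.

\smallskip\noindent\textbf{Step 3:} The weighted estimate.

Consider the space $\ell^1$ with the weight $\varpi(k)=\exp\big(\sigma'(N^{1/2}+|k|)^{1/2}\big)$. We have $\varpi(k)\le\exp(\sigma'|k-k'|^{1/2})\varpi(k')$, so $[\,\cdot\,]_{\sigma'}$ dominates the operator norm on this space. The Lipschitz constant of $\log\varpi$ is at most $N^{-1/4}$. Hence $\varpi$ varies by a bounded factor on each cluster, and $\Xi_0^{-1}$ has weighted norm at most $CN^{2d+5}$. By \eqref{off} the same holds for $\Xi^{-1}$, and then for $L^{-1}$ by the block inversion formula. Since
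\[
1\le\varpi(k)\exp(-\sigma'|k|^{1/2})\le\exp(2N^{1/4}),
\]
the norm of $L(m)^{-1}$ on $\cW_{\sigma'}$ is at most $CN^{2d+5}\exp(2N^{1/4})$ throughout $X(E',b)$. Finally, $L$ has Lipschitz constant $O(N^2)$. The identity
\[
L(m)^{-1}-L(m')^{-1}=L(m)^{-1}\big(L(m')-L(m)\big)L(m')^{-1}
\]
then gives $|L^{-1}|_{\sigma'}\le N^C\exp(4N^{1/4})\le\exp(N^{0.3})$.
\end{proof}

\section{From formal solutions to true solutions}\label{sectrue}

Let $b$, $a$, $Q$, $\hat Z$ be as in Proposition \ref{propcont}, with $\delta=s^\nu$. We set $\hat W=\hat w(\hat Z)$, which is a series in $s$, and $\beta=1/(4\tau+8)$.

\begin{proposition}\label{proptrue}
There are positive constants $s_0$, $C$ and $C_M$, $M\in\mathbb N$, with the following property. Let $\mathcal G$ be the set of $(m,s)\in E_b\times(0,s_0]$ for which \eqref{range}--\eqref{bif} has a real solution satisfying
\begin{equation}\label{asymp}
|z-\hat Z^{[M]}(m,s)|+\|w-\hat W^{[M]}(m,s)\|_1\le C_Ms^M\qquad\text{for all }M.
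\end{equation}
Then $\mathcal G$ is closed in $E_b\times(0,s_0]$, and for each $s\in(0,s_0]$,
\[
\meas\{m\in E_b:\ (m,s)\notin\mathcal G\}\le C\delta^{\alpha\beta}.
\]
\end{proposition}

\begin{proof}
For any choice of the constants with $s_0$ small, $\mathcal G$ is closed, because closed balls of $\cW_1$ are compact in $\cW_{1/2}$. To prove the measure estimate, we fix a small $s>0$ and set
\[
R=|\hat Z^{[0]}|_\cA+3,\qquad N_i=2^i\delta^{-\beta},\qquad\sigma_0=2,\qquad\sigma_{i+1}=\sigma_i-(\log N_i)^{-2}.
\]
Then $\sigma_i\ge3/2$ for all $i$.

Near a solution of $P_{N_i}\Phi(z,w)=0$, $w=P_{N_i}w$, at which $L_{N_i}$ is invertible, this equation defines $w$ as a holomorphic function of $z$. Substituting this function in $B$ gives a map $G_i(z)$. We define $h_i$ by \eqref{defh}, with $G_i$ in place of $\hat G$.

We shall construct compact sets $E_b=E^0\supset E^1\supset\cdots$, and real pairs $(z_i,w_i)$ on $X^i=X(E^i,b)$ with $w_i=P_{N_i}w_i$, such that:
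\begin{itemize}
\item[(a)] $P_{N_i}\Phi(z_i,w_i)=0$ and $|L_{N_i}(z_i,w_i)^{-1}|_{\sigma_i}\le\exp(N_i^{0.3})$;
\item[(b)] $h_i(z_i)=0$ and $|\partial_zh_i(z_i)^{-1}|_\cA\le(2-2^{-i})s^{-a-1}$;
\item[(c)] $\meas(E^i\setminus E^{i+1})\le CN_i^{-\alpha}$ and $|z_{i+1}-z_i|_\cA+|w_{i+1}-w_i|_{\sigma_{i+1}}\le\exp(-N_i^{0.35})$.
\end{itemize}
All the maps below act pointwise in $m$. Thus their derivatives in $z\in\cA(X^i)^r$ are given by the ordinary partial derivatives at each $m$, and Cauchy's estimates bound these in the norm of $\cA(X^i)$.

\smallskip\noindent\textbf{Step 1:} The first approximation.

Let $N=N_0$, so that $\delta N^{2\tau+4}=\delta^{1/2}$. For $|z|_\cA\le R$, Lemma \ref{lemD} shows that
\begin{equation}\label{contr}
w\longmapsto\delta D^{-1}P_N\big(g(v+w)-\eta\partial_t^2w\big)
\end{equation}
is a contraction of ratio $O(\delta^{1/2})$ of the unit ball of $\cA(X_b;P_N\cW_2)$. Let $W(z)$ be its fixed point. At this point $|L_N^{-1}|_2\le CN^{2\tau+2}$.

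For each $M$, both $\Phi(z,\hat w^{[M]})$ and $(1-P_N)\hat w^{[M]}$ are $O(\delta^{M+1})$ in the norm $|\cdot|_2$. For the second we use that $\hat w^{[M]}$ is bounded in $|\cdot|_3$. So $P_N\hat w^{[M]}$ is a fixed point of \eqref{contr} up to $O(\delta^M)$, and $|W(z)-\hat w^{[M]}(z)|_2=O(\delta^M)$. Thus $G_0$ has the asymptotic expansion $\hat G$. By Cauchy's estimates, $h_0$ and its derivatives have the expansions given by $\hat h$, uniformly for $|z|_\cA\le R-1$.

Let $M>2a$. By \eqref{family}, at the point $\hat Z^{[M]}$ we have $h_0=O(s^{M+1})$ and $(\partial_zh_0)^{-1}=O(s^{-a})$. The second derivatives of $h_0$ are bounded. Lemma \ref{newton} gives a zero of $h_0$ at distance $O(s^{M+1-a})$ from $\hat Z^{[M]}$, and this zero is unique in a ball of radius $cs^a$. Let $z_0$ be the zero obtained for $M=2a+1$, and let $w_0=W(z_0)$. Then (a) and (b) hold for $i=0$.

By uniqueness, any larger $M$ gives the same zero once $s$ is small enough. So $(z_0,w_0)$ has the asymptotic expansion $(\hat Z,\hat W)$. As long as (c) holds, we therefore have $|z_i|_\cA\le R-2$ and $|w_i|_{\sigma_i}\le1/2$.

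\smallskip\noindent\textbf{Step 2:} The inductive step.

Assume that $(z_i,w_i)$ has been constructed, and put
\[
N=N_i,\qquad\Lambda=\exp(N^{0.3}),\qquad\kappa=\exp(-N^{0.4}).
\]
Since $1/s\le N^{1/\beta}$, any fixed power of $N$ or of $1/s$ is negligible compared with $\Lambda$. Any fixed power of $\Lambda$ is negligible compared with $1/\kappa$. Both statements hold uniformly in $i$ as $s\to0$.

Proposition \ref{propinv} provides a set $E^{i+1}$ such that $|L_{2N}(z_i,w_i)^{-1}|_{\sigma_{i+1}}\le\Lambda$ on $X^{i+1}$. We now work on $X^{i+1}$. The first two derivatives of $P_N\Phi$ and $P_{2N}\Phi$ are $O(N^2)$ on the bounded sets under consideration.

Let $|z-z_i|_\cA\le\Lambda^{-3}$. By (a) and Lemma \ref{newton}, $P_N\Phi(z,\cdot)$ has a zero $W(z)$ with $|W(z)-w_i|_{\sigma_i}\le CN^2\Lambda^{-2}$ and $W(z_i)=w_i$. Next,
\[
|P_{2N}\Phi(z,W(z))|_{\sigma_{i+1}}=\delta\,|(P_{2N}-P_N)g(v+W(z))|_{\sigma_{i+1}}\le\exp\big(-N^{1/2}(\log N)^{-2}\big).
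\]
Also, $L_{2N}(z,W(z))$ differs from $L_{2N}(z_i,w_i)$ by $O(N^4\Lambda^{-2})$, so its inverse has norm at most $2\Lambda$. A second application of Lemma \ref{newton} gives a zero $W^+(z)$ of $P_{2N}\Phi(z,\cdot)$ with
\[
|W^+(z)-W(z)|_{\sigma_{i+1}}\le\kappa,\qquad|L_{2N}(z,W^+(z))^{-1}|_{\sigma_{i+1}}\le4\Lambda\le\exp(N_{i+1}^{0.3}).
\]

The maps $G_i=B(z,W(z))$ and $G_{i+1}=B(z,W^+(z))$ are holomorphic and bounded on the ball of radius $\Lambda^{-3}$, and they differ by $O(\kappa)$. We apply Cauchy's estimates on the ball of half this radius. There $h_i$, $h_{i+1}$ and their first two derivatives are bounded by $\Lambda^C$, and their differences are bounded by $\Lambda^C\kappa$. The exponent $C$ depends on $Q$ but not on $i$.

By (b) and Lemma \ref{newton}, $h_{i+1}$ has a real zero $z_{i+1}$ with $|z_{i+1}-z_i|_\cA\le\Lambda^C\kappa$. The inverses of $\partial_zh_{i+1}(z_{i+1})$ and $\partial_zh_i(z_i)$ differ by at most $\Lambda^C\kappa\le2^{-i-1}$. We set $w_{i+1}=W^+(z_{i+1})$. Then
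\[
|w_{i+1}-w_i|_{\sigma_{i+1}}\le\kappa+|W(z_{i+1})-W(z_i)|_{\sigma_i}\le\Lambda^C\kappa .
\]
This proves (c), as well as (a) and (b) at the rank $i+1$.

\smallskip\noindent\textbf{Step 3:} Passing to the limit.

Let $E^\infty=\bigcap_iE^i$ and $X^\infty=X(E^\infty,b)$. By (c), $\meas(E_b\setminus E^\infty)\le C\delta^{\alpha\beta}$, and $(z_i,w_i)$ converges in $\cA(X^\infty;\C^r\times\cW_{3/2})$ to a real pair $(z_\infty,w_\infty)$. By (a), this pair solves \eqref{range}. It differs from $(z_0,w_0)$ by $O(s^M)$ for every $M$, so it satisfies \eqref{asymp} at all the points of $X^\infty$, for suitable constants $C_M$. It only remains to prove \eqref{bif}.

\smallskip\noindent\textbf{Step 4:} The bifurcation equation.

We first take $m\in X_b$ with $\operatorname{Im}m\ge b/2$. All the constants in this step are uniform in such $m$. By Lemma \ref{lemD}, $D^{-1}\Pi^\perp$ and $D^{-1}\Pi^\perp\partial_t^2$ are bounded on each $\cW_\sigma$. Let $z\in\C^r$ with $|z|\le R$, and let $s$ be small and, for the moment, complex. Then \eqref{contr} is a contraction of ratio at most $1/2$ of the unit balls of $\cW_1$ and $\cW_2$ for every $N$. This includes $N=\infty$, where $P_\infty=\Pi^\perp$. Denote the fixed point by $W_N(s,z)$.

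The function $W_\infty$ is holomorphic, and its Taylor series in $s$ is $\hat w$. Hence $\hat G$ and $\hat h$ converge, for $|z|\le R-1$, to bounded holomorphic functions $G_\infty$ and $h_\infty$.

We claim that $\hat Z$ converges too. For small $s\ne0$ we apply Lemma \ref{newton} at $\hat Z^{[2a+1]}$, as in Step 1. It gives a zero $Z(s)$ of $h_\infty(s,\cdot)$ at distance $O(|s|^{a+2})$ from this point, and this zero is unique in the ball of radius $c|s|^a$. The function $Z$ is holomorphic and bounded on a punctured disc, so it extends holomorphically to $s=0$. By the uniqueness in Lemma \ref{hensel} over $\C$, its Taylor series is $\hat Z$. The Taylor series of $G_\infty(s,Z(s))$ is then $\hat G(\hat Z)=0$, so that
\begin{equation}\label{exact}
B\big(Z(s),W_\infty(s,Z(s))\big)=0.
\end{equation}

We return to our fixed $s>0$, and assume in addition that $m\in X^\infty$. Since $\|w_i(m)\|_1\le1/2$, the implicit function used to define $h_i$ at $m$ is $W_{N_i}$. Moreover,
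\[
\|W_N-W_\infty\|_1\le2\|(1-P_N)W_\infty\|_1\le2\exp(-N^{1/2}).
\]
Thus $h_i\to h_\infty$ uniformly for $|z|\le R-1$. It follows that $h_\infty(s,z_\infty(m))=0$ and $w_\infty(m)=W_\infty(s,z_\infty(m))$. By \eqref{asymp}, $z_\infty(m)$ lies in the ball of uniqueness, so $z_\infty(m)=Z(s)$. Now \eqref{exact} shows that $B(z_\infty,w_\infty)$ vanishes at $m$.

Finally, let $\mu\in E^\infty$. As a function of $m$, $B(z_\infty,w_\infty)$ is continuous on the cone of vertex $\mu$ and holomorphic in its interior. It vanishes on the part where $\operatorname{Im}m\ge b/2$. Hence it vanishes on the whole cone, and in particular at $\mu$. This shows that $(\mu,s)\in\mathcal G$.
\end{proof}

\section{Multiple periodic solutions on most small energy levels}\label{secproof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m_0\in\mathcal C_q$ be generic. Proposition \ref{propformal} gives $n$ regular formal solutions at $m_0$ with different signatures, and we may use the same $\nu$ for all of them. Proposition \ref{propcont} continues them to series $\hat Z_1,\dots,\hat Z_n$ on a common set $X_b$. Any two of the signatures differ at $m_0$, either in their first component or in one coefficient of the second. By continuity, after decreasing $b$, the signatures are pairwise different at each $m\in E_b$.

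We apply Proposition \ref{proptrue} to each $\hat Z_i$. For a small $\delta_0$, let $\mathcal B_m$ be the set of $\delta\in(0,\delta_0)$ such that $(m,\delta^{1/\nu})$ lies outside at least one of the $n$ sets $\mathcal G$. These sets are Borel. With $c_0=\alpha\beta/2$, Fubini's theorem gives
\[
\int_{E_b}\int_{\mathcal B_m}\delta^{-1-c_0}\,d\delta\,dm\le C\int_0^{\delta_0}\delta^{c_0-1}\,d\delta<\infty .
\]
For almost every $m\in E_b$ the inner integral is finite, and so $\meas(\mathcal B_m\cap(0,t))=O(t^{1+c_0})$. We fix such an $m$ and set
\[
\cE=\{\delta^2:\ 0<\delta<\delta_1,\ \delta\notin\mathcal B_m\},
\]
where $\delta_1\le\delta_0$ is small. Then \eqref{density} holds with $c=c_0/2$, which depends only on $d$.

For $\eps=\delta^2\in\cE$ we have $n$ real solutions $u_i=v_i+w_i\in\cW_1$ of \eqref{range}--\eqref{bif}. They give smooth periodic solutions $\psi_i$ of \eqref{KG} with energy $\eps$. The statements on their asymptotic behaviour follow from \eqref{asymp}, since each formal solution has $\hat v(0)\ne0$ and $\ord\hat\eta\ge1$. As $v_i\ne0$, the minimal period of $u_i$ is $2\pi$.

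Suppose that $\psi_i$ is a time translate of $\psi_{i'}$, with $i\ne i'$. Then $\omega_i=\omega_{i'}$, and $u_i$ is a time translate of $u_{i'}$. Hence $[v_i]=[v_{i'}]$ in $\CP$ and $J(u_i)=J(u_{i'})$. But the limit of $[v_i]$ and the asymptotic expansion of $J(u_i)$ form the signature of $\hat Z_i$ at $m$. The signatures being different, this is impossible if $\delta_1$ is small enough.

The conclusion thus holds for almost every $m$ in $E_b$, which is a neighborhood of $m_0$ in $\mathcal C_q$. Countably many such neighborhoods cover the generic points of $\mathcal C_q$. Taking the union over $q$, and then the intersection over the eigenvalues $\la$, we obtain the set $\mathcal M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Let $\cE^p$ be the intersection of the sets given by Theorem \ref{main} for the first $p$ distinct eigenvalues. Choose $\eps_p>0$, with $\eps_{p+1}\le\eps_p/2$, so that $\meas((0,\eps)\setminus\cE^p)\le\eps/p$ for $\eps\le\eps_p$. We also take $\eps_p$ so small that, on the levels $\eps\le\eps_p$ in $\cE^p$, the solutions attached to these $p$ eigenvalues have different minimal periods. Set
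\[
\cE_*=\bigcup_{p\geq1}\ \cE^p\cap(\eps_{p+1},\eps_p].
\]
Each level $\eps\in\cE_*$ with $\eps\le\eps_p$ carries at least $p$ geometrically distinct periodic solutions. For $\eps_{p+1}<\eps\le\eps_p$,
\[
\meas((0,\eps)\setminus\cE_*)\le\frac\eps p+\sum_{p'>p}\frac{\eps_{p'}}{p'}\le\frac{3\eps}p .
\]
So $\cE_*$ has density one at $0$.
\end{proof}

\end{document}
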